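# Exponential mixing for compact group extensions of Anosov systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every accessible $C^\infty$ extension of a transitive Anosov flow or diffeomorphism by a compact connected Lie group is exponentially mixing, for the lift of every Hölder equilibrium state. No condition is imposed on the dimension, on bunching, or on the transverse regularity of the invariant foliations. The proof gives a spectral gap for the twisted transfer operators of the coding shift, uniformly over the representations of the group. As a consequence, the frame flow of every closed negatively curved manifold of odd dimension other than $7$ is exponentially mixing.

## 1. Introduction

Gibbs states of the bilateral shift mix exponentially. The classical proof passes to the unilateral shift [PP]. Marra and Smania [MS] obtained a spectral gap for the bilateral shift itself, on the tensor product of a space of functions of the future and a space of distributions of the past.

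The problem changes when the system has neutral directions. The basic example is the *frame flow* of a negatively curved manifold, which transports orthonormal frames along geodesics. Such a system is a group extension of a bilateral shift. It has one transfer operator for each irreducible representation of the group, with a unitary weight that couples the past to the future. Exponential mixing requires a gap that is uniform over all these operators.

Dolgopyat [D1] introduced the method for obtaining uniform gaps for flows. Liverani [L] and Stoyanov [St] treated contact Anosov flows, and Tsujii and Zhang [TZ] treated smooth mixing Anosov flows in dimension three.

For compact extensions, the qualitative theory goes back to Brin [Br]; see also Burns and Wilkinson [BW]. Frame flows are ergodic in odd dimensions other than $7$ (Brin and Gromov [BrG]), and under pinching conditions in the other dimensions [CLMS]. Superpolynomial mixing was proved by Dolgopyat [D2] for extensions of diffeomorphisms, and by Cekić and Lefeuvre [CL] for extensions of flows. Exponential rates are known for extensions of expanding maps [D2], for locally symmetric spaces [Mo], and for certain extensions with $C^1$ foliations [Si]. To our knowledge, it has remained open whether accessible extensions, or frame flows in variable curvature, mix exponentially; see [CL, §4.1.2].

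We answer the first question in general, and the second for all ergodic frame flows outside dimensions $4$ and $8$. The proof has three parts.

1. Stable holonomy between nearby unstable leaves is, up to a very small error, a polynomial in the jets of stable leaves with smooth coefficients. We divide out a *maximal smooth bundle of relations* among these jets. A drift inequality then makes holonomy nondegenerate at most scales (Sections 4 and 5).
2. At every place and scale, holonomy stays at polynomial distance from every proper subgroup (Section 6).
3. We combine these facts with a cancellation argument for central frequencies, and with expansion in Lie groups for the other frequencies (Sections 7 and 8).

Several ideas come from earlier work. Jets of stable leaves along unstable leaves are the *templates* of [TZ], developed in [EPZ, Ts]. The cancellation scheme is that of [D1], with a variable scale as in [TZ]. Polynomial approximation is used in the spirit of Yomdin [Y], and drift functions as in [EM]. Section 8 uses the method of Bourgain and Gamburd [BG], in the form given by Benoist and de Saxcé [BdS], and the product theorem of He and de Saxcé [HdS]. Expansion was first combined with transfer operators in [BGS].

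## 2. Group extensions and the bilateral shift

### 2.1. Extensions

Let $\phi^t$ be a topologically transitive $C^\infty$ Anosov flow on a closed connected manifold $M$. Let $K$ be a compact connected Lie group and $P\to M$ a principal $K$-bundle. An **extension** of $\phi^t$ is a $C^\infty$ flow $\Phi^t$ on $P$ that covers $\phi^t$ and commutes with $K$. The group $G=K\times\mathbb R$ acts on $P$ by $q(k,t)=\Phi^t(qk)$. We give $G$ a bi-invariant metric.

Extensions of transitive Anosov diffeomorphisms are defined in the same way, and we study them through their suspensions with roof $1$. Put $G_0=G$ for flows and $G_0=K$ for diffeomorphisms.

Write the Lie algebra of $G_0$ as $\mathfrak z\oplus\mathfrak s$, with $\mathfrak z$ central and $\mathfrak s$ semisimple. The group $S=K/Z(K)$ is a product of simple groups $S_i$, with projections $\pi_i\colon G\to S_i$. A form $\ell\in\mathfrak z^*$, extended by zero, gives a homomorphism $\ell\circ\log$ near the identity. We denote it also by $\ell$.

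The strong stable and unstable foliations lift to $G$-invariant foliations $W^s,W^u$ of $P$. With an adapted metric, $\Phi^t$ contracts stable leaves by at least $e^{-\lambda t}$ and expands unstable leaves by a factor in $[e^{\lambda t},e^{\Lambda t}]$. Local leaves vary continuously in the $C^\infty$ topology and Hölder continuously in the $C^0$ topology [HPS, PSW]. By interpolation, they vary $\beta$-Hölder continuously in every $C^r$ topology, with $\beta>0$ *independent of $r$*.

### 2.2. Accessibility and flat quotients

Let $O,O'$ be nearby local unstable leaves. For $q\in O$ there is a unique $h_{O,O'}(q)\in G_0$ near the identity such that $W^s_{loc}(q)$ meets $O'h_{O,O'}(q)$. The element $h_{O,O'}(q_1)^{-1}h_{O,O'}(q_2)$ is the holonomy of a quadrilateral with two stable and two unstable sides.

The extension is **accessible** if any two points are joined by a path made of stable and unstable arcs. For a diffeomorphism, this refers to the space before suspension. The extension has a **flat quotient** if, for $\varpi$ equal to some $\pi_i$ or some $\ell\ne0$, the map $\varpi\circ h_{O,O'}$ is constant for all sufficiently small and close $O,O'$.

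**Lemma 2.1.** *An accessible extension is topologically transitive and has no flat quotient.*

*Proof.* Recurrent points are dense, so transitivity is Brin's theorem [Br].

Suppose $\varpi$ gives a flat quotient. Every point near $q_0$ is uniquely of the form $q'g$, with $g$ small, $q'\in W^u_{loc}(q'')$ and $q''\in W^s_{loc}(q_0)$. Set
$$T(q'g)=\varpi(g).\tag{2.1}$$
The map $T$ is constant on local unstable leaves by construction, and on local stable leaves by flatness. Two such maps differ by a locally constant left factor. Their level sets therefore form a topological foliation of positive codimension, and each accessibility class lies in a leaf. This contradicts accessibility. $\square$

### 2.3. Coding

We write a bilateral sequence as $z=x.y$, with *past* $x=(z_i)_{i<0}$ and *future* $y=(z_i)_{i\ge0}$. Concatenations are always assumed admissible. The set of futures beginning with a word $v$ is denoted by $[v]$.

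Markov partitions [Bo, BR] give a mixing subshift of finite type $(\Sigma,\sigma)$ and Hölder maps $p\colon\Sigma\to P$ and $a\colon\Sigma\to G$ with the following properties.

- **(C1)** We have $p(\sigma z)=p(z)a(z)$, and the time component $\mathsf t$ of $a$ is positive. The map $(z,k,t)\mapsto p(z)(k,t)$, for $0\le t<\mathsf t(z)$, is onto. It is one-to-one over orbits that are dense in both time directions. The $K$-invariant lift of an equilibrium state of a Hölder potential is the normalized image of $\nu\times\text{Haar}$, for a Gibbs state $\nu$ on $\Sigma$.
- **(C2)** The value $a(z)$ depends only on $(z_i)_{i\le0}$. Each set $U_x=\{p(x.y)\}_y$ lies in one leaf of $W^u$, has bounded diameter there, and is the closure of its interior.

To get (C2), lift the usual coding to $P$ and slide it along $G$-orbits, as in Sinai's lemma. Replacing $\mathsf t$ by a Birkhoff average keeps it positive. For diffeomorphisms we take $\mathsf t=1$.

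Put $a_n=a\,(a\circ\sigma)\cdots(a\circ\sigma^{n-1})$ and $a(x,v)=a_{|v|}(x.v\ldots)$.

### 2.4. Quadrilaterals

Define
$$h_{x,x'}(y)=\lim_n a_n(x'.y)\,a_n(x.y)^{-1},\qquad \Delta(x,x';y,y')=h_{x,x'}(y)^{-1}h_{x,x'}(y').$$
Then $p(x'.y)h_{x,x'}(y)\in W^s(p(x.y))$, so $h_{x,x'}$ is the symbolic form of $h_{O,O'}$. We have
$$h_{x',x''}h_{x,x'}=h_{x,x''},\qquad h_{x,x'}(vy)=a(x',v)\,h_{xv,x'v}(y)\,a(x,v)^{-1}.\tag{2.2}$$
A **quadrilateral of the word** $w$ is an element $\Delta(xw,x'w;y,y')$. By (2.2), it is conjugate to $\Delta(x,x';wy,wy')$.

The element $\Delta$ is the holonomy of the loop through $x.y,\ x.y',\ x'.y',\ x'.y$. Read backwards, $\Sigma$ codes $\Phi^{-t}$, after another change of $p$ along $G$-orbits. This exchanges pasts with futures. It replaces $\Delta$ by its inverse, conjugated by an element depending only on $x.y$. We call this *time reversal*.

Fix $\theta_0<1$, valid in both time directions, such that $\theta_0\ge e^{-\beta\lambda\min\mathsf t}$ and such that $p,a$ are Lipschitz for the usual metric with parameter $\theta_0$. If $x,x'$ share their last $n$ letters, then $d(h_{x,x'},1)\le C\theta_0^n$.

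**Lemma 2.2.**

A. *For every long word $w$ there is a ball in $M$ of radius $e^{-C|w|}$ such that the holonomy of any quadrilateral in this ball is conjugate to a quadrilateral of $w$.*

B. *Suppose the extension is transitive. Given $\epsilon>0$ and a word $w^*$, there is $m$ such that, for every $x$, the elements $a(x,u)$ with $|u|\le m$ and $u$ ending in $w^*$ project to an $\epsilon$-dense subset of $K$.*

*Proof.* A. Fix a word whose cylinder is coded into the interior of a Markov rectangle. Take a sequence centered at $w$, with copies of this word at bounded distance on both sides of $w$. An orbit starting $e^{-C|w|}$-close to the coded point follows it and crosses both rectangles. By the Markov property, it has a code with $w$ in the same place. If two opposite vertices of a quadrilateral have codes $xwy$ and $x'wy'$, the other two have codes $xwy'$ and $x'wy$.

B. Take an orbit in $P$ that is dense in both directions. It has a unique code, and it visits all the open sets just constructed. So its code has a dense forward orbit under the skew product on $\Sigma\times K$. Finitely many initial segments of this code end in $w^*$ and give an $\epsilon/2$-dense set. Precede them by a connecting word and a long block of the past of the code. $\square$

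### 2.5. Transfer operators

For each letter $\mathsf a$, fix a past $x^{\mathsf a}$ that can precede it. Put $p'(x.y)=p(x.y)h_{x^{y_0},x}(y)$. By (2.2), $p'\circ\sigma=p'\tau$, where $\tau$ depends only on the future. Its products $\tau_n$, defined like $a_n$, satisfy
$$\tau_{|v|}(vy)=a(x^{v_0},v)\,h_{x^{y_0},x^{v_0}v}(y).\tag{2.3}$$
In particular, if $y_0=y'_0$, then
$$\tau_{|v|}(vy)^{-1}\tau_{|v|}(vy')=\Delta(x^{y_0},x^{v_0}v;y,y').\tag{2.4}$$

Let $\varphi$ be the normalized one-sided potential of $\nu$. Choose $\theta\in(\theta_0,1)$ so that $\varphi$ is Lipschitz for the metric with parameter $\theta$. Denote the Lipschitz seminorm by $|\cdot|_\theta$ and the norm by $\|\cdot\|_\theta$. For an irreducible unitary representation $\rho$ of $G_0$, let
$$\mathcal L_\rho f(y)=\sum_{\mathsf a}e^{\varphi(\mathsf ay)}\rho(\tau(\mathsf ay))^{-1}f(\mathsf ay).$$
For diffeomorphisms, $\rho$ is applied to the $K$-component. We write $\mathcal L$ when $\rho$ is trivial, so that $\mathcal L1=1$.

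Write $d\rho|_{\mathfrak z}=ib\ell$, with $b\ge0$ and $|\ell|=1$. Put $b'=\|d\rho|_{\mathfrak s}\|$ and $|\rho|=b+b'$.

## 3. Main results: uniform spectral gap and exponential mixing

**Theorem 1 (Uniform Spectral Gap).** *Suppose the extension is topologically transitive and has no flat quotient. Given $\nu$, $\theta$ and $b_0>0$, there are $C,c>0$ such that*
$$\|\mathcal L_\rho^n\|_\theta\le C(1+|\rho|)^Ce^{-cn}$$
*for all $n\ge0$ and all irreducible unitary representations $\rho$ of $G_0$ with $|\rho|\ge b_0$.*

**Theorem 2 (Exponential Mixing).** *Let $\Phi^t$ be a $C^\infty$ extension of a transitive Anosov flow or diffeomorphism by a compact connected Lie group. Suppose it is accessible or, more generally, transitive with no flat quotient. Let $\mu$ be the $K$-invariant lift of the equilibrium state of a Hölder potential. For every $\alpha>0$ there are $C,c>0$ such that*
$$\Big|\int f_1\cdot f_2\circ\Phi^t\,d\mu-\int f_1\,d\mu\int f_2\,d\mu\Big|\le Ce^{-ct}\|f_1\|_{C^\alpha}\|f_2\|_{C^\alpha}$$
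*for all $t\ge0$, with $t$ an integer in the case of a diffeomorphism.*

**Theorem 3 (Frame Flows).** *Let $X$ be a closed connected oriented $C^\infty$ Riemannian manifold of negative curvature and dimension $n\ge3$. Its frame flow is exponentially mixing, for the volume and for all measures $\mu$ as above, in each of the following cases.*

A. *$n$ is odd and $n\neq7$.*

B. *$n\ne4,8$ and the frame flow is ergodic for the volume.*

### 3.1. What is left out?

Transitivity is necessary for mixing. Extensions with a flat quotient are not treated. They include the flat bundles given by homomorphisms $\pi_1(M)\to SU(2)$ with dense image, where the question is tied to the spectral gap problem for dense subgroups [BG]. Dimensions $4$ and $8$ are missing from Theorem 3 because we cannot exclude a flat quotient there. We also use $C^\infty$ smoothness in an essential way.

From now on we assume the hypotheses of Theorem 1. Constants $C,c>0$ may change from line to line.

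## 4. Sections along unstable leaves

### 4.1. Smooth cocycles

A **smooth cocycle** is a continuous vector bundle $\mathcal F\to P$ with a linear lift of the $G$-action. We require its transition functions and the action to be $C^\infty$ along $W^u$, with all leafwise derivatives continuous. Exterior powers of $\mathcal F$ and its bundle of leafwise $1$-jets are again smooth cocycles. We fix inner products with the same regularity.

Let $B_x$ be the closed $R_0$-neighborhood of $U_x$ in its leaf, where $R_0$ exceeds the diameters of all the $U_x$. Any two of its points are joined within it by a path of length at most $3R_0$. We have $B_{xv}a(x,v)^{-1}\subset B_x$.

For a family $\mathbf s=(s_\iota)$ of sections over $B_x$, put
$$|j^l\mathbf s|=\sup_\iota|j^ls_\iota|,\qquad \|\mathbf s\|_r=\sup_{B_x}|j^r\mathbf s|,$$
where $j^l$ is the leafwise $l$-jet. Let $\mathbf s^v$ be the push-forward of $\mathbf s$ by $a(x,v)$, restricted to $B_{xv}$.

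There is $\kappa$, *independent of $r$*, with the following property. If $g\in G$ has time component $t\in[0,n\max\mathsf t]$, with $n\geq1$, then
$$e^{-\kappa n}|\mathbf s|(q)\le|g_*\mathbf s|(qg)\le e^{\kappa n}|\mathbf s|(q),\qquad |j^rg_*\mathbf s|(qg)\le C_re^{\kappa n}\sum_{l\le r}e^{-\lambda lt}|j^l\mathbf s|(q).\tag{4.1}$$
Indeed, the action on $r$-jets is block triangular, with diagonal blocks acting on $\mathrm{Sym}^l(TW^u)^*\otimes\mathcal F$. In a product of $n$ such matrices, each term has at most $r$ off-diagonal factors. The resulting power of $n$ is at most $C_re^n$.

### 4.2. A drift inequality

A **random continuation** of $x$ is a random future in which each admissible letter has conditional probability at least $c_0$, given the earlier letters. We fix $c_0>0$ so that $\nu$, conditioned on any word, qualifies in both time directions.

Given $\mathbf s$ and $\varsigma\ge0$, define
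$$V(v)=\log^+\frac{\|\mathbf s^v\|_r}{\max\{\inf|\mathbf s^v|,\ \varsigma e^{-\kappa|v|}\}},$$
and assume $V(\emptyset)<\infty$. By (4.1), $V(vv')\le V(v)+2\kappa|v'|+C_r$.

**Lemma 4.1.** *Fix $Q>0$. For all large $r$, then all large $m$, then all small $\eta>0$, there is $C$ such that*
$$\mathbb E\big(e^{\eta V(vv')}\mid v\big)\le e^{-\eta Qm}e^{\eta V(v)}+C,\qquad |v'|=m,$$
*for all $x,\mathbf s,\varsigma$ and every random continuation. Consequently, for a random word $v$ of any given length,*
$$\mathbb E\,e^{\eta V(v)}\le C\big(1+e^{\eta(V(\emptyset)-Q|v|)}\big).\tag{4.2}$$

*Proof.* We may take $v=\emptyset$ in the first inequality. Choose $r$ with $\lambda r\min\mathsf t>Q+2\kappa+2$. For a large $n$, put $\delta=e^{-\lambda rn\max\mathsf t}$.

*Case I. $|j^{r-1}\mathbf s|\le\delta\|\mathbf s\|_r$ on $U_x$.* Let $|u|=n$, and let $t$ be the time component of $a(x,u)$. The set $B_{xu}a(x,u)^{-1}$ lies within $R_0e^{-\lambda t}$ of $U_x$. On it, Taylor's formula gives $|j^l\mathbf s|\le C_re^{-\lambda(r-l)t}\|\mathbf s\|_r$. By (4.1), we can fix $n$ so that
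$$\|\mathbf s^u\|_r\le e^{-(Q+\kappa+1)n}\|\mathbf s\|_r .$$

*Case II. Otherwise.* Then some $s_\iota$ satisfies $\sup_{U_x}|s_\iota|\ge\delta'\|\mathbf s\|_r$, for a uniform $\delta'>0$. If not, we pass to a limit of pasts, of points, and of normalized sections in $C^{r-1}$. The limit section has a nonzero $(r-1)$-jet at some $p(x.y)$, and it vanishes on $p(x.[u])$ for a long prefix $u$ of $y$. This is impossible, since that set is the closure of its interior.

Hence there is a word $u$, of fixed length $m'\geq n$, such that $|s_\iota|\ge\delta'\|\mathbf s\|_r/2$ on $B_{xu}a(x,u)^{-1}$. So $V(u)\le C$.

Now let $m$ be large. Suppose Case I holds for every $\mathbf s^u$ with $|u|\le m-m'$ a multiple of $n$. Then $V(v')\le(V(\emptyset)-Qm)^+$ for all $v'$ of length $m$, and the inequality follows.

If this fails, some $v'$ of length $m$ has $V(v')\le C$, and this word has probability at least $c_0^m$. The expectation is then at most
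$$(1-c_0^m)\,e^{\eta(2\kappa m+C_r)}e^{\eta V(\emptyset)}+C,$$
which suffices for small $\eta$. Iteration gives (4.2). $\square$

**Lemma 4.2.** *Let $W_k\ge0$ be adapted to a filtration $(\mathcal A_k)$, with $\mathbb EW_0\le C$ and $\mathbb E(W_{k+1}\mid\mathcal A_k)\le\frac34W_k+C$. For every $\gamma>0$ there are $R,c>0$ such that*
$$\mathbb P\big(\#\{k<n:W_k>R\}\ge\gamma n\big)=O(e^{-cn}).$$

*Proof.* We have $\mathbb E(W_{k+1}+R\mid\mathcal A_k)\le e^{C/R}(7/8)^{1_{W_k>R}}(W_k+R)$. Hence $(8/7)^{\#\{k<n:W_k>R\}}$ has expectation $O(e^{Cn/R})$. Take $R$ large and apply Markov's inequality. $\square$

## 5. Jets of stable leaves

### 5.1. A linear model for holonomy

Fix $N\ge1$. Consider the $N$-jets at $q\in P$ of submanifolds of the stable dimension that are transverse to $W^u(q)G$. Take a chart $(X,Y)$ in which the local leaf of $W^u(q)G$ is $\{X=0\}$. Such a jet is a graph
$$Y=Y(q)+\sum_{1\le|I|\le N}\zeta_IX^I.$$
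Give the components of $\zeta_I$ the weight $|I|$. Let $\mathcal E_q$ be the space of real polynomials in these components of weight at most $N$.

This space does not depend on the chart. In another chart $(X',Y')$, the function $X'$ vanishes on $\{X=0\}$. So, along the graph, the coefficient of $X^I$ has weight at most $|I|-1$ in $X'$, and at most $|I|$ in $Y'$. The first property passes to the inverse series $X(X')$. Substitution shows that $\zeta'_I$ has weight at most $|I|$.

The same computation shows that $G$ acts on $\mathcal E$. Charts can be chosen continuously with the leaf, so $\mathcal E$ is a smooth cocycle. It has an invariant section $1$. It also has an invariant linear form $\xi$, given by evaluation at the jet of $W^s(q)$. We have $\xi(1)=1$, and $\xi$ is $\beta$-Hölder along unstable leaves for every $N$.

**Lemma 5.1.** *Let $F$ range over a $C^\infty$-bounded set of real functions defined near the identity of $G\times G$. Let $O',O''$ be local unstable leaves within a small distance $\delta$ of $O$. There is a section $\psi$ of $\mathcal E$ over $O$ such that $\|\psi\|_r\le C_{N,r}$ for every $r$, and*
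$$|F(h_{O,O'},h_{O,O''})-\xi(\psi)|\le C_N\delta^{\beta N}.$$

*Proof.* Use uniformly smooth coordinates $(X,u,g)$ in which $G$ acts on the last variable and $O=\{X=0,\ g=1\}$. The stable leaf of $(0,u,1)$ is a graph $X\mapsto(X,u+\zeta(X),\chi(X))$. Also
$$O'=\{(\epsilon\,\mathsf x(u),u,\vartheta(u))\},\qquad\epsilon=\delta^\beta,$$
with $\mathsf x,\vartheta$ bounded in every $C^r$. Therefore
$$h_{O,O'}(u)=\vartheta(u+\zeta(X))^{-1}\chi(X),\qquad\text{where } X=\epsilon\,\mathsf x(u+\zeta(X)).$$
Do the same for $O''$, and regard $\epsilon$ as a variable.

By induction, the coefficient of $\epsilon^l$ in $X$ is a polynomial of weight at most $l-1$ in the Taylor coefficients of $(\zeta,\log\chi)$. So the coefficient of $\epsilon^l$ in $F(h_{O,O'},h_{O,O''})$ is a polynomial of weight at most $l$. Its coefficients are uniformly smooth in $u$. Let $\psi$ be the Taylor polynomial of order $N$ in $\epsilon$. The remainder is $O(\epsilon^{N+1})$, because stable leaves are uniformly smooth. $\square$

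### 5.2. Relations

The function $\xi(\psi)$ can be small while $\psi$ is large. The following construction removes this degeneracy.

For each $r$, consider the largest rank of a $C^r$ subbundle of $\ker\xi$ over a nonempty open subset of an unstable leaf. This integer is nonincreasing in $r$. So it equals some $k_0$ for all $r\ge r_0$, where $r_0\geq1$.

Fix $r>r_0$. A **relation** is a nowhere vanishing $C^{r+1}$ section $\omega$ of $\Lambda^{k_0}\mathcal E$ whose values are products of vectors of $\ker\xi$. Relations exist on some open set, and $G$ carries relations to relations. That open set contains a $G$-translate of some $B_x$. Hence each letter can be preceded by a past $x^*$ such that $B_{x^*}$ carries a relation.

Given a relation $\omega$ and a family $(\psi_\iota)$ of sections of $\mathcal E$, put
$$E=1\wedge\omega,\qquad \Gamma_\iota=j^1(\psi_\iota\wedge\omega)\wedge j^1E,\qquad \mathcal N=\frac{\sup_\iota|\Gamma_\iota|}{|E|^2}.$$
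These constructions commute with push-forward. Contraction with $\xi$ gives
$$i_\xi E=\omega,\qquad i_\xi(\psi\wedge\omega)=\xi(\psi)\,\omega.\tag{5.1}$$
In particular, $|E|$ and $|\omega|$ are comparable.

We regard functions on $U_x$ as functions of the future $y$. The oscillation of a family of functions means the supremum of their oscillations.

**Lemma 5.2.** *Suppose that, on $B_x$ and for some $\epsilon\ge0$,*
$$\|E\|_{r+1}\le R\inf|E|,\qquad \|\Gamma\|_r\le R\max\{\inf|\Gamma|,\ \epsilon\inf|E|^2\}.$$
*Then, for all $q\in U_x$ and all words $v$,*
$$\operatorname{osc}_{[v]}\xi(\psi)\le C_R\theta_0^{|v|}(\mathcal N(q)+\epsilon),\qquad \mathcal N(q)\le C_R(\operatorname{osc}_{U_x}\xi(\psi)+\epsilon).$$

*Proof.* Normalize $\inf|E|=1$, and put $\mathsf n=\|\Gamma\|_r$. Then $\mathsf n\le C_R(\mathcal N(q)+\epsilon)$.

Fix $\iota$, and let $\Psi=\psi_\iota\wedge\omega$. Orthogonal projection gives $j^1\Psi=f\,j^1E+\Psi^\perp$, with $\|\Psi^\perp\|_r\le C_R\mathsf n$. In a trivialization this reads
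$$\Psi=fE+\Psi^\perp_0,\qquad d\Psi=f\,dE+\Psi^\perp_1.$$
Hence $df\otimes E=\Psi_1^\perp-d\Psi_0^\perp$, and $\|df\|_{r-1}\le C_R\mathsf n$. Integrating along paths in $B_x$, we find a constant $\alpha$ with
$$\|\Psi-\alpha E\|_r\le C_R\mathsf n.$$
By (5.1), the function $\xi(\psi_\iota)-\alpha$ has $\beta$-Hölder norm at most $C_R\mathsf n$. This proves the first inequality. It also allows us to take $\alpha=\xi(\psi_\iota)(q)$.

For the second inequality we may assume $\mathcal N(q)>\epsilon$. Choose $\iota$ with $|\Gamma_\iota(q)|\ge\mathsf n/C_R$. Then $(\Psi-\alpha E)/\mathsf n$ is bounded in $C^r$, and its $1$-jet at $q$ is bounded away from zero.

Suppose $\operatorname{osc}_{U_x}\xi(\psi_\iota)/\mathsf n$ could be arbitrarily small. Pass to a limit as in Case II of Lemma 4.1. We get a $C^{r-1}$ section of $\Lambda^{k_0+1}\mathcal E$ with decomposable values and a nonzero $1$-jet at a point $q$. By (5.1), it is annihilated by $i_\xi$ on a set that contains $q$ and is the closure of its interior.

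The section is therefore nonzero on an open subset of that set. There it defines a $C^{r-1}$ subbundle of $\ker\xi$ of rank $k_0+1$, which contradicts the definition of $k_0$. Since $\mathcal N(q)\le C\mathsf n$, the lemma follows. $\square$

### 5.3. Regularity at most scales

Fix $A\ge3$ and a $C^\infty$-bounded set of real functions $F$ near the identity of $G$. Let $w$ be a word of large length $n$. A **holonomy family** over $w$ is a family $\mathbf f$ of functions
$$y\mapsto\alpha F(h_{x',x''}(y)),\qquad x',x''\text{ ending in }w,\quad|\alpha|\le e^{An}.$$
Let $y$ be a random continuation of $w$.

**Proposition 5.3.** *To each holonomy family one can attach random variables $\mathcal N_j\ge0$ and $Z_j\ge1$, for $0\le j\le An$, with $Z_j$ depending only on $u=y_0\dots y_{j-1}$, such that:*

i. *$C^{-1}\mathcal N_j\le\mathcal N_{j+1}\le C\mathcal N_j$. Moreover, $\mathcal N_j$ is monotone under inclusion of families, and homogeneous under multiplication of the family by a positive constant.*

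ii. *$\mathbb EZ_n\le C$, $\ Z_{j+1}\le CZ_j$, and $\mathbb E(Z_{j+m}\mid u)\le\frac12Z_j+C$.*

iii. *If $Z_j\le R$, then for every word $v$,*
$$\operatorname{osc}_{[uv]}\mathbf f\le C_R(\theta_0^{|v|}\mathcal N_j+e^{-An}),\qquad\mathcal N_j\le C_R(\operatorname{osc}_{[u]}\mathbf f+e^{-An}).$$

*The constants $m,C,C_R$ do not depend on $n$, $w$, the family or the random continuation.*

*Proof.* Choose $N$ with $\theta_0^{\beta N}<e^{-3A}$. Let $x=x^*w$, so that $h_{x',x''}=h_{x,x''}h_{x,x'}^{-1}$. A bounded number of steps earlier, $B_x$ lies in a local leaf. Apply Lemma 5.1 there, and push forward using (2.2). For each $(F,x',x'')$ we obtain a section $\psi$ on $B_x$, which we fix once and for all. The section $\alpha\psi$ represents the corresponding member of $\mathbf f$ up to an error $e^{-An}$.

Push the relation from $B_{x^*}$ to $B_x$, and form $E$ and $\Gamma$. By (4.1),
$$\|E\|_{r+1}\le C_re^{\kappa n},\qquad\|\Gamma\|_r\le C_re^{(A+2\kappa)n},\qquad\inf|E^u|\ge c_re^{-\kappa(n+|u|)}.$$
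Define $V_E$ as in Section 4.2, with order $r+1$ and $\varsigma=0$. Define $V_\Gamma$ with order $r$ and $\varsigma=e^{-(A+2\kappa(A+1)+1)n}$. Then $\varsigma\le e^{-An}\inf|E^u|^2$ for $|u|\le An$.

For large $n$, both $V_E(\emptyset)$ and $V_\Gamma(\emptyset)$ are at most $Qn$, with $Q$ independent of $r$. We now choose $r$ for this $Q$ in Lemma 4.1. Put
$$Z_j=e^{\eta V_E(u)}+e^{\eta V_\Gamma(u)},$$
and let $\mathcal N_j$ be the value of $|\Gamma^u|/|E^u|^2$ at $p(\sigma^j(x.y))$.

Then (i) follows from (4.1) and the construction. Item (ii) follows from Lemma 4.1, after replacing $m$ by a multiple. Item (iii) is Lemma 5.2. $\square$

Write $|\mathbf f|$ for the pointwise supremum of the absolute values of the members of $\mathbf f$.

**Corollary 5.4 (Harnack inequality).** *Outside a set of words $v$ of length $3n$ and probability $O(e^{-cn})$,*
$$\sup_{[v]}|\mathbf f|\le2\inf_{[v]}|\mathbf f|+Ce^{-An}.$$

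*Proof.* By Lemma 4.2, outside an exponentially small event, $Z_j\le R$ for at least $cn$ times $j\in[n,2n]$. Consider such a time, and let $C'$ be a large constant.

If $\mathcal N_j\le C'e^{-An}$, then (iii) gives the conclusion for every $v$ beginning with $u$.

Otherwise, by (iii), some member of $\mathbf f$ has absolute value at least $\mathcal N_j/(5C_R)$ at a point of $[u]$. On the cylinder $[uv']$ containing that point, with $|v'|=m'$ fixed and large, the family has oscillation at most $\mathcal N_j/(10C_R)$. The conclusion then holds for every $v$ beginning with $uv'$.

Thus each such time gives conditional probability of success at least $c_0^{m'}$. Apply this at successive stopping times that are at least $m'$ apart. $\square$

## 6. Holonomy has finite order everywhere

For a long word $w$, let $D_\ell(w)$ be the maximum of $|\ell(\Delta)|$ over the quadrilaterals of $w$.

**Proposition 6.1.** *There is $A_0$ such that, for every long word $w$ and every unit $\ell\in\mathfrak z^*$, we have $D_\ell(w)\ge e^{-A_0|w|}$. For every $i$, some quadrilateral $\Delta$ of $w$ satisfies $d(\pi_i\Delta,1)\ge e^{-A_0|w|}$.*

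*Proof.* There is no flat quotient. So we can find $O,O'$ such that $f=F\circ h_{O,O'}$ is nonconstant on a ball $B(q_0,\varrho)$, with $B(q_0,3\varrho)\subset O$. Here $F$ is $\ell$, or a coordinate of $\pi_i$. By compactness, finitely many pairs serve for all unit $\ell$, with a uniform lower bound on the oscillation. The estimates below are then uniform in $\ell$.

Choose $N$ with $\beta\lambda N>\Lambda+3$. Fix an order $r_1$ for which Lemma 5.2, and Lemma 4.1 with $Q=1$, apply. We will then choose $\epsilon>0$ small, and finally $r$ much larger than $1/\epsilon$.

Every open subset of an unstable leaf contains a point whose forward orbit projects densely to $M$. After moving $O$ slightly, we may therefore assume that it carries a relation of class $C^{r+1}$.

*Step 1. A scale at which $f$ is regular.* Put $f_t=f\circ\Phi^{-t}$ and $O_t=\Phi^tB(q_0,(2-1/t)\varrho)$, with closed balls. Let
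$$\Omega(t)=\max\{|f_t(q)-f_t(q')|:\ q,q'\in O_t,\ d(q,q')\le e^{-\epsilon t}\},$$
where distances are leafwise. Subdividing the image of a path gives $\Omega(t)\ge ce^{-(\Lambda+1)t}$. Hölder continuity gives $\Omega(t)\le Ce^{-\beta\lambda t}$.

Fix $t_0$ with $e^{-\beta\lambda t_0}\le1/16$. The two bounds imply that, for large $n$, some $t\in[n,Cn]$ satisfies $\Omega(t+t_0)\le\Omega(t)/4$.

Fix such a $t$. Write $\Omega=\Omega(t)$ and $\delta=e^{-\epsilon t}$, and let $q,q'$ realize the maximum. The balls of radius $\delta e^{-(\Lambda+1)t_0}$ about $q$ and $q'$ are mapped by $\Phi^{t_0}$ into $O_{t+t_0}$. So on each of them $f_t$ is within $\Omega/4$ of its central value.

*Step 2. A ball on which the Wronskian is large.* Near $q$, the function $f_t$ is a smooth function of the holonomy to a leaf at distance $O(e^{-\lambda t})$. Lemma 5.1 gives $\psi$ with
$$|f_t-\xi(\psi)|\le Ce^{-(\Lambda+3)t}.$$
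For every real $\alpha$, we thus have $|\xi(\psi)-\alpha|\ge\Omega/5$ on one of the two balls.

Let $\omega$ be the push-forward of the relation. Put $E=1\wedge\omega$ and $\Psi=\psi\wedge\omega$. By (4.1), their $C^r$ norms are at most $C_re^{Ct}$, and $|E|\ge c_re^{-Ct}$, with $C$ independent of $r$.

Rescale $B(q,2\delta)$ to unit size, and let $\bar E,\bar\Psi$ be the Taylor polynomials of degree $r-1$. The errors are $O(\delta^re^{Ct})$ in the rescaled $C^r$ norm. For large $r$, this is negligible compared with $\Omega\inf|E|$.

Choose $\alpha$ so that $\bar\Psi-\alpha\bar E$ is orthogonal to $\bar E$ in $L^2$ of the rescaled ball. It is bounded, because $|\Psi|\le C|E|$. By (5.1) and the equivalence of norms on polynomials,
$$\|\bar\Psi-\alpha\bar E\|\ge c\,\Omega\,\|\bar E\|.$$

If two vector polynomials satisfy $j^1P_1\wedge j^1P_2\equiv0$, they are linearly dependent. Indeed, where $P_2\ne0$ we have $P_1=f_0P_2$ with $df_0=0$. Orthonormal pairs of polynomials of degree less than $r$ form a compact set. So there is a ball of definite rescaled size on which both the normalized Wronskian and the normalized $\bar E$ are bounded below.

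Undoing the rescaling, we find a ball $B'$ of radius $c\delta$ on which
$$\mathcal N\ge c\Omega,\qquad\|E\|_{r_1+1}\le C\delta^{-r_1-1}\inf|E|,\qquad\|\Gamma\|_{r_1}\le C\delta^{-r_1-2}\inf|\Gamma|.\tag{6.1}$$

*Step 3. Transport to an arbitrary ball.* In this step, constants in exponents and in bounds of the form $C\epsilon t$ do not depend on $\epsilon$ or $r$, for large $t$.

Let $\mathcal B\subset M$ be any ball of radius at least $\delta$. Join a code of the center of $B'$ to a code of the center of $\mathcal B$, keeping $C\epsilon t$ letters of each next to the junction. This gives a ball $B''\subset B'$ of radius $\delta^C$, and a time $s\in[0,C\epsilon t]$, such that $\Phi^sB''$ lies over $\frac12\mathcal B$.

The ball $B''$ contains $B_xg^{-1}$, for some past $x$ and some $g\in G$ with time component in $[0,C\epsilon t]$. Push $E$ and $\Gamma$ forward to $B_x$. By (6.1) and (4.1), the functions $V_E,V_\Gamma$, taken with $\varsigma=0$, start below $C\epsilon t$. By (4.2), both are bounded by a constant at some word of length at most $C\epsilon t$.

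Along the way, $\mathcal N$ loses at most a factor $e^{C\epsilon t}$. Lemma 5.2 now gives
$$\operatorname{osc}_{B''}\xi(\psi)\ge c\,\Omega\,e^{-C\epsilon t}.$$
Choose $\epsilon<\lambda/2$ with $C\epsilon<1/2$. Then there are $q_1,q_2\in B''$ with
$$|f_t(q_1)-f_t(q_2)|\ge e^{-(\Lambda+2)t}.$$

The corresponding quadrilateral has stable sides of length $O(e^{-\lambda t})$, so its image under the flow at time $s$ lies in $\mathcal B$. Take for $\mathcal B$ the ball of Lemma 2.2.A, and take $n=C|w|/\epsilon$. Since $t\le Cn$, the proposition follows. $\square$

We now pass from the simple factors to all subgroups. Let $\mathcal W$ be the orthogonal complement of the invariant vectors in $\Lambda^*\mathfrak s_{\mathbb C}$. The group $G$ acts on it unitarily through $S$.

*Every proper closed connected subgroup of $S$ fixes a unit vector of $\mathcal W$.* If its Lie algebra is not an ideal, project the Plücker vector of that algebra to $\mathcal W$. If it is an ideal, take a vector of the complementary ideal.

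**Proposition 6.2.** *There is $A_1$ with the following property. Let $uv$ be a long word. Let $x,y$ be such that $\Delta(x,x';y,y')$ is defined for all $x'.y'\in\Sigma$ with $x'$ ending in $u$ and $y'\in[v]$. Then, for every unit $e\in\mathcal W$,*
$$\sup_{x',y'}|\Delta(x,x';y,y')e-e|\ge e^{-A_1|uv|}.$$

*Proof.* Call the supremum $\delta$, and put $w=uv$. For pasts $x'v$ ending in $w$, define $e_{x'v}=a(x',v)^{-1}h_{x,x'}(y)e$. By (2.2), for any two pasts $X,X'$ ending in $w$ and any future $Y$,
$$|h_{X,X'}(Y)e_X-e_{X'}|\le2\delta.\tag{6.2}$$

Fix $X_0=x_0w$ and $Y$, and a small $\epsilon_0>0$. Define $X_l=X_{l-1}u_lw$ for $1\le l\le m$, and put
$$g_l=a(X_0,u_1w\cdots u_lw)\,h_{X_0,X_l}(Y).$$
We choose each $u_l$ to end with a fixed long suffix of $x_0$. Then the factor contributed by the last copy of $w$ is close to $a(x_0,w)$, and $h_{X_0,X_l}(Y)$ is close to $1$. By Lemma 2.2.B, we can choose the $u_l$ successively so that the $g_l$ are $\epsilon_0$-dense in $S$. Both $m$ and the lengths $|u_l|$ are bounded independently of $w$.

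Let $W=wu_1w\cdots u_mw$. Let $\Delta$ be a quadrilateral of $W$ with first past $X_m$, conjugated by $a(X_0,u_1w\cdots u_mw)$. Applying (6.2) at each copy of $w$ gives
$$|(\Delta-1)g_le_{X_0}|\le8\delta\qquad(1\le l\le m).$$
The function $g\mapsto(\Delta-1)ge_{X_0}$ belongs to a fixed finite-dimensional space of smooth functions on $S$. Its Lipschitz constant is therefore bounded by a constant times its supremum. For small $\epsilon_0$, that supremum is at most $16\delta$.

Choose an irreducible summand of $\mathcal W$ in which $e_{X_0}$ has a component of definite size, and a factor $S_i$ acting nontrivially on it. By Schur orthogonality, $\|\Delta-1\|\le C\delta$ on this summand. Since $\Delta$ is close to $1$, we get $d(\pi_i\Delta,1)\le C\delta$.

By (2.2), every quadrilateral of $W$ is a product of two conjugates of such elements or their inverses. Proposition 6.1 gives $C\delta\ge e^{-A_0|W|}$, and $|W|\le C|w|$. $\square$

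## 7. The operator $\mathcal L_\rho$ at central frequencies

For $|\rho|\ge1$, put $\|f\|_\rho=\|f\|_\infty+|f|_\theta/|\rho|$. In this section and the next we prove that, for large $|\rho|$, there is $l\le C\log|\rho|$ such that
$$\|\mathcal L_\rho^lf\|_\infty\le|\rho|^{-c}\|f\|_\rho.\tag{7.1}$$
We will use the standard Lasota–Yorke inequality
$$|\mathcal L_\rho^lf|_\theta\le C(1+|\rho|)\|f\|_\infty+\theta^l|f|_\theta.\tag{7.2}$$
In this section we assume $b'\le|\rho|^{\epsilon_1}$, for a small $\epsilon_1>0$ fixed in Section 7.2.

### 7.1. Words at a prescribed scale

Write $D=D_\ell$ and define
$$\tilde D(w)=\sup_{u,v}\theta^{-|u|-|v|}D(uwv).$$
We set $\tilde D=\infty$ on the finitely many short words. Then
$$\tilde D(uwv)\le\theta^{|u|+|v|}\tilde D(w).\tag{7.3}$$

Given a small $\varepsilon>0$, let $n=\lfloor\log(1/\varepsilon)/(5A_0)\rfloor$. Words of length at most $4n$ have $\tilde D>\varepsilon$. There is $C_0$ such that $\theta^{-|u|-|v|}D(uwv)\le\varepsilon^2$ whenever $|uwv|\ge C_0n$.

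A word $w$ is **minimal** if $\tilde D(w)\le\varepsilon$ and no proper subword has this property. Distinct occurrences of minimal words in a sequence have distinct left ends and distinct right ends.

**Proposition 7.1.** *There are $c,c_*>0$, independent of $\ell$ and $\varepsilon$, such that the following holds outside a set of $\nu$-measure $O(e^{-cn})$. At least $cn$ indices $i\in[0,n)$ are left ends of minimal words $w$ with $D(w)\ge c_*\varepsilon$.*

We call these words **good**.

*Proof.* Condition on $z_{[0,2n)}$. For $0\le i<n$, let $\mathbf f_i$ consist of the functions $\theta^{-|u|}\ell(h_{x',x''})$, where $x',x''$ end in $uz_{[i,2n)}$ and $|u|\le C_0n+i$. Then $\theta^{-1}\mathbf f_i\subset\mathbf f_{i+1}$.

Apply Proposition 5.3 over $z_{[n,2n)}$, with $A$ large. In particular we require $e^{-An}\le\varepsilon^2\theta^{C_0n}$. Index time by the position $j$ in $z$, and denote the resulting variables by $\mathcal N(i,j)$ and $Z(i,j)$. If $Z(i,j)\le R$ and $w=z_{[i,j)}$, then for all $u,v$,
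$$\theta^{-|u|-|v|}D(uwv)\le C_R\big((\theta_0/\theta)^{|v|}\mathcal N(i,j)+\varepsilon^2\big),\qquad\mathcal N(i,j)\le C_R(\tilde D(w)+\varepsilon^2).\tag{7.4}$$

Define
$$I(j)=\#\{i\in[0,n):\tilde D(z_{[i,j)})\le\varepsilon\},\qquad I^*(j)=\#\{i\in[0,n):\mathcal N(i,j)\le\varepsilon\}.$$
Both count initial segments of $[0,n)$. By Proposition 5.3.i, $\mathcal N(i+1,j)\ge\theta^{-1}\mathcal N(i,j)$, and $I^*$ is $L$-Lipschitz for a constant $L\ge1$.

*Claim A. Given $\gamma>0$, there is $R$ such that, outside an exponentially small event, all but $\gamma n$ times $j\in[3n,(C_0+2)n]$ satisfy*
$$Z(i,j-1),\ Z(i,j)\le Re^{|i-I^*(j)|}\quad\text{for all }i.$$

Call these times *regular*. To prove the claim, first fix a deterministic $L$-Lipschitz function $\mathsf p$. Put $j_k=3n+km$ and
$$W_k=\sum_ie^{-\kappa_1|i-\mathsf p(j_k)|}Z(i,j_k),\qquad\text{where } e^{\kappa_1Lm}=3/2.$$
This process satisfies the hypotheses of Lemma 4.2, uniformly in $\mathsf p$.

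There is a set of at most $Cn\,e^{Cn/R_1}$ such functions $\mathsf p$ that approximates every possible $I^*$ within $R_1$. For large $R_1$, the union of the exceptional events is still exponentially small. The bound $Z(i,j+1)\le CZ(i,j)$ handles the times between the $j_k$. This proves Claim A.

*Claim B. There is $R'=R'(R)$ such that, at a regular time $j$, both $I(j-1)$ and $I(j)$ are within $R'$ of $I^*(j)$. If moreover $w=z_{[i,j)}$ is minimal and $0\le i<n$, then*
$$\tilde D(w)\ge\varepsilon/R',\qquad\theta^{-|u|-|v|}D(uwv)\le\tfrac12\tilde D(w)\quad\text{whenever }|v|>R'.\tag{7.5}$$

Apply (7.4), at times $j-1$ and $j$, to those of the indices $I^*(j)-1$ and $I^*(j)$ that lie in $[0,n)$. We get $\tilde D\le C\varepsilon$ at the first index and $\tilde D\ge c\varepsilon$ at the second. Now (7.3) gives the first assertion.

If $z_{[i,j)}$ is minimal, then $I(j-1)\le i<I(j)$. So $Z(i,j-1)$ and $Z(i,j)$ are bounded. By (7.4), $\mathcal N(i,j-1)\ge c\varepsilon$ and $\mathcal N(i,j)\le C\varepsilon$. These two numbers are comparable, and (7.4) gives (7.5) after increasing $R'$. This proves Claim B.

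Take first $\gamma=1/(2L)$. The function $I$ is nondecreasing, vanishes up to time $4n$, and equals $n$ from time $(C_0+1)n$ on. Between consecutive regular times $j<j'$, it increases by at most $2R'+L(j'-j)$. If $I$ has $k$ jumps, it follows that
$$n\le k(2R'+L)+n/2.$$
At each jump $j$, except possibly the last, the word $z_{[I(j)-1,j)}$ is minimal. So at least $c'n$ minimal words start in $[0,n)$, for a constant $c'>0$.

Now apply both claims again, with $\gamma$ much smaller than $c'/C_0$. All but $\gamma n$ of these words satisfy (7.5), with a larger $R'$.

Their right ends lie in $O(C_0)$ intervals of length $n$. By time reversal and the invariance of $\nu$, all but $O(C_0\gamma n)$ of them also satisfy (7.5) with $|u|>R'$ in place of $|v|>R'$. A word with both properties has
$$D(w)\ge\theta^{2R'}\tilde D(w)\ge\theta^{2R'}\varepsilon/R'.\qquad\square$$

### 7.2. Cancellation

Put $C_1=8/(1-\theta)$, $\delta_0=1/(4C_1)$ and $\varepsilon=\delta_0/b$. The maximal cylinders $[w]$ with $\tilde D(w)\le\varepsilon$ will be called **atoms**. Each good word defines an atom.

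For $y,y'$ in one atom, with longest common prefix $w$, let
$$d(y,y')=b\tilde D(w)+C_2(1+b')\theta^{|w|}.$$
Atoms have length greater than $4n$. We fix $\epsilon_1$ so that the second term tends to $0$ as $|\rho|\to\infty$. Then $d$ is an ultrametric on each atom, bounded by $2\delta_0$.

For a letter $\mathsf a$, the points $\mathsf ay,\mathsf ay'$ lie in one atom, and $d(\mathsf ay,\mathsf ay')\le\theta d(y,y')$. By (2.4), for large $C_2$, both $\varphi$ and $\rho\circ\tau$ differ at these two points by at most $d(y,y')$.

Call a pair $(f,H)$, with $H>0$, **$C'$-regular** if $|f|^2\le H$ and, on each atom,
$$|f(y)-f(y')|\le C'd(y,y')\sqrt{H(y)},\qquad|\log H(y)-\log H(y')|\le C'd(y,y').$$
Suppose $(f,H)$ is $C_1$-regular. A termwise estimate and the Cauchy–Schwarz inequality show that $(\mathcal L_\rho f,\mathcal LH)$ is regular with constant $\theta C_1+6=C_1-2$.

**Lemma 7.2.** *There are $m$ and $c_1>0$ such that, for large $|\rho|$ and every $C_1$-regular pair, each good atom contains a point where*
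$$|\mathcal L_\rho^mf|^2\le(1-c_1)\mathcal L^mH.$$

*Proof.* Choose $y,y'$ in the atom, and pasts $x,x'$, with $b|\ell(\Delta(x,x';y,y'))|\ge c_*\delta_0$. Let $v,v'$ be the last $m$ letters of $x,x'$. Put $\Delta_v=\tau_m(vy)^{-1}\tau_m(vy')$, and define $\Delta_{v'}$ likewise.

By (2.2), $\ell(\Delta)$ is additive in the pair of pasts. So (2.4) and (7.3) give, for large $m$,
$$c_*\delta_0/2\le b|\ell(\Delta_v)-\ell(\Delta_{v'})|\le\delta_0.\tag{7.6}$$

Suppose the conclusion fails at both $y$ and $y'$. Normalize $\mathcal L^mH(y)=1$. Put $f_m=\mathcal L_\rho^mf$ and $X_u(y)=\rho(\tau_m(uy))^{-1}f(uy)$. Then
$$\sum_{|u|=m}e^{\varphi_m(uy)}\Big(|X_u(y)-f_m(y)|^2+H(uy)-|f(uy)|^2\Big)=1-|f_m(y)|^2\le c_1.$$
The same sum at $y'$ is at most $2c_1$.

For fixed $m$, let $c_1\to0$ and $|\rho|\to\infty$. Then $X_v=f_m+o(1)$ at both points, and $H(vy)=1+o(1)$. Regularity gives $|f(vy)-f(vy')|=O(\theta^m)$. Also $\rho(\Delta_v)=e^{ib\ell(\Delta_v)}+o(1)$. Hence
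$$f_m(y')=e^{-ib\ell(\Delta_v)}f_m(y)+O(\theta^m)+o(1).$$
The same holds for $v'$. Since $|f_m(y)|=1+o(1)$, this contradicts (7.6) if $m$ is large. $\square$

*Proof of (7.1) when $b'\le|\rho|^{\epsilon_1}$.* Let $\|f\|_\rho\le1$. Put $f_0=\mathcal L_\rho^{l_0}f$, where $l_0=O(\log|\rho|)$ and $|\rho|\theta^{l_0}\le1$. On each atom,
$$|f_0(y)-f_0(y')|\le\Big(1+\frac3{1-\theta}\Big)d(y,y').$$
So $(f_0,1)$ is $C_1$-regular. We construct $C_1$-regular pairs
$$f_i=\mathcal L_\rho^if_0,\qquad H_i=(1-\eta1_{J_i})\mathcal LH_{i-1},\qquad H_0=1,$$
with $\eta>0$ small and $J_i=\emptyset$ for $i<m$.

For $i\ge m$ we have $\mathcal L^mH_{i-m}\le(1-\eta)^{-m}\mathcal LH_{i-1}$. By Lemma 7.2, each good atom contains a point where $|f_i|^2\le(1-c_1/2)\mathcal LH_{i-1}$. By regularity, the same holds with $c_1/4$ on a $d$-ball of fixed radius $c_2$ about that point. Let $J_i$ be the union of these balls.

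Since $d$ is an ultrametric, $1_{J_i}$ is $c_2^{-1}$-Lipschitz on atoms. So $(f_i,H_i)$ is $C_1$-regular for small $\eta$. Thus
$$\int|f_n|^2\,d\nu\le\int H_n\,d\nu=\int\prod_{i=1}^n(1-\eta1_{J_i}\circ\sigma^i)\,d\nu.$$

By (7.3), the ball chosen in a good atom $[w]$ contains a cylinder $[wv]$, with $|v|=m'$ fixed. Reveal the letters of $z$ from left to right. Whenever a good word starting at some $i\in[m,n)$ is completed, the next $m'$ letters force $\sigma^iz\in J_i$ with conditional probability at least $c_0^{m'}$.

By Proposition 7.1, there are $cn$ such stopping times, at least $m'$ apart, except with probability $O(e^{-cn})$. The last integral is therefore at most
$$O(e^{-cn})+(1-\eta c_0^{m'})^{cn}\le|\rho|^{-c'}.$$

Finally, the spectral gap of $\mathcal L$ and (7.2) give
$$|\mathcal L_\rho^lf_n|\le\mathcal L^l|f_n|\le\int|f_n|\,d\nu+C|\rho|e^{-cl}.$$
Taking $l=C\log|\rho|$ proves (7.1). $\square$

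## 8. The operator $\mathcal L_\rho$ at semisimple frequencies

The preceding argument does not apply when $b'$ is large, because a quadrilateral at the critical scale can nearly fix a given vector. We prove instead that the cocycle does not concentrate near subgroups.

**Proposition 8.1.** *There are $A_2\ge1$ and $C,c>0$ with the following property. Fix a word $u$, a future $y$, unit vectors $e,e'\in\mathcal W$, and integers $l\ge7n$. The words $v$ of length $l$ such that $uvy$ is admissible and*
$$|\tau_{|uv|}(uvy)e-e'|\le e^{-A_2n}$$
*have total $\nu$-measure at most $Ce^{-cn}$.*

*Proof.* We may assume $n$ is large. By the Gibbs property, we can absorb all but the last $7n$ letters of $v$ into $u$. Write $v=v_1wv_2$, with $|v_1|=|v_2|=3n$ and $|w|=n$, and fix $w$. Up to a bounded factor, the law of $(v_1,v_2)$ is a product. Each of its factors is dominated by a constant times a random continuation of $w$, in the corresponding direction.

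Let $\mathsf P$ be the probability of our event for this product measure. Take independent copies $v_1',v_2'$. By two applications of Cauchy–Schwarz, all four pairs in $\{v_1,v_1'\}\times\{v_2,v_2'\}$ belong to the event with probability at least $\mathsf P^4$.

Write $g(v_1,v_2)=\tau_{|uv|}(uv_1wv_2y)$, and put
$$X=x^{u_0}uv_1w,\quad X'=x^{u_0}uv_1'w,\quad Y=v_2y,\quad Y'=v_2'y,\quad g_0=a(x^{u_0},uv_1w).$$
By (2.2) and (2.3),
$$g(v_1,v_2)\,g(v_1',v_2)^{-1}g(v_1',v_2')\,g(v_1,v_2')^{-1}=g_0\,\Delta(X,X';Y,Y')\,g_0^{-1}.$$
On the fourfold event, this element moves $e'$ by at most $4e^{-A_2n}$.

Fix $v_1,v_2$, and put
$$e''=g_0^{-1}e',\qquad\Xi(x',y')=|\Delta(X,x';Y,y')e''-e''|.$$
It suffices to show that $\Xi(X',Y')>4e^{-A_2n}$, outside an exponentially small set of pairs $(v_1',v_2')$.

Let $A=7A_1+3$ and $m=\lfloor\gamma n\rfloor$, with $\gamma\in(0,1)$. Consider a word $u'$ of length $3m$. The real coordinates of the functions
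$$y'\mapsto\Delta(X,x';Y,y')e''-e'',\qquad x'\text{ ending in }u'w,$$
form a holonomy family over $w$. By Corollary 5.4, outside a set of $v_2'$ of probability $O(e^{-cn})$,
$$\sup_{x'}\ \sup_{y'\in[v_2']}\Xi(x',y')\le C\sup_{x'}\Xi(x',Y')+Ce^{-An}.\tag{8.1}$$
The constant $c$ does not depend on $\gamma$, and there are $e^{O(\gamma n)}$ words $u'$. We fix $\gamma$ so small that (8.1) holds for all $u'$ simultaneously, outside an exponentially small set of $v_2'$.

Fix such a $v_2'$. After time reversal, the coordinates of $x'\mapsto\Delta(X,x';Y,Y')e''-e''$ form a holonomy family over the first $m$ letters of $w$. Apply Corollary 5.4 again, with exponent $2A/\gamma$. Outside an exponentially small set of $v_1'$, the suffix $u'$ of $v_1'$ satisfies
$$\sup_{x'\text{ ending in }u'w}\Xi(x',Y')\le C\,\Xi(X',Y')+Ce^{-An}.\tag{8.2}$$

By Proposition 6.2, the left side of (8.1) is at least $e^{-7A_1n}$. Combining (8.1) and (8.2) gives $\Xi(X',Y')\ge ce^{-7A_1n}$. We take $A_2=7A_1+1$. $\square$

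Let $P_\delta$ be the normalized indicator function of the $\delta$-ball about $1$ in $S$. The next statement is the flattening lemma of [BG, BdS]. We explain in the Appendix how [HdS] gives it for semisimple groups.

**Proposition 8.2.** *Given $C,c,\gamma>0$, there is $k$ such that the following holds for small $\delta$. Let $\mathsf m$ be a symmetric probability on $S$. Suppose that, for all $\varrho\ge\delta$, it gives mass at most $C\varrho^c$ to the $\varrho$-neighborhood of every coset of a proper closed connected subgroup. Then $\|\mathsf m^{*k}*P_\delta\|_2\le\delta^{-\gamma}$.*

*Proof of (7.1) when $b'>|\rho|^{\epsilon_1}$.* Let $\|f\|_\rho\le1$ and $\delta=|\rho|^{-2}$. Take $l=7\lceil\log(1/\delta)\rceil$, and $l_0=O(\log|\rho|)$ with $\theta^{l_0}\le\delta$.

On each cylinder $[u]$ of length $l_0$, the function $f$ is constant up to $|\rho|^{-1}$. Given $y$ and $u$, let $\mathsf m$ be the law in $G_0$ of $\tau_{l_0+l}(uvy)$, where $|v|=l$ and $v$ has weight proportional to $e^{\varphi_{l_0+l}(uvy)}$. Put $\rho(\mathsf m)=\int\rho\,d\mathsf m$. Then
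$$|\mathcal L_\rho^{l_0+l}f(y)|\le\max_u\|\rho(\mathsf m)\|+|\rho|^{-1}.$$

If a subgroup $H$ fixes $e\in\mathcal W$, then any element within $\varrho$ of $gH$ sends $e$ within $C\varrho$ of $ge$. By Proposition 8.1 and the Gibbs property, the projection of $\mathsf m$ to $S$ satisfies the nonconcentration hypothesis of Proposition 8.2. So does the projection of the symmetric measure $\mathsf m*\check{\mathsf m}$, where $\check{\mathsf m}$ is the image of $\mathsf m$ under inversion.

For unit vectors $e_1,e_2$, the function $|\langle\rho(g)e_1,e_2\rangle|$ descends to $S$. It is $O(|\rho|)$-Lipschitz, and its $L^2$ norm is $(\dim\rho)^{-1/2}$. Therefore
$$\|\rho(\mathsf m)\|^{2k}=\big\|\rho\big((\mathsf m*\check{\mathsf m})^{*k}\big)\big\|\le\delta^{-\gamma}(\dim\rho)^{-1/2}+C|\rho|\delta.$$
Weyl's dimension formula gives $\dim\rho\ge cb'$. With $\gamma=\epsilon_1/8$, the right side is $O(|\rho|^{-\epsilon_1/4})$. Since $k$ does not depend on $\rho$, this proves (7.1). $\square$

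## 9. Uniform gap and decay of correlations

*Proof of Theorem 1.* For large $|\rho|$, (7.1) and (7.2) give $\|\mathcal L_\rho^l\|_\rho\le|\rho|^{-c}$ for some $l\le C\log|\rho|$. All powers of $\mathcal L_\rho$ are uniformly bounded in this norm. Iteration gives the required estimate.

The remaining representations form a compact set of nontrivial ones. It suffices to show that each has spectral radius less than $1$.

Suppose not. By quasicompactness, $\mathcal L_\rho f=e^{i\vartheta}f$ for some $f\ne0$. Since $|f|\le\mathcal L|f|$, the norm $|f|$ is constant. Strict convexity then gives
$$f(vy)=e^{i\vartheta|v|}\rho(\tau_{|v|}(vy))f(y).$$
Let $y_0=y_0'$, and let $v$ run through longer and longer suffixes of a past $x$. By (2.4),
$$f(y)=\rho(\Delta(x^{y_0},x;y,y'))f(y').$$
The choice $x=x^{y_0}$ shows that $f(y)=f(y')$. So all these quadrilaterals fix one nonzero vector.

Restrict $y,y'$ to a long cylinder, so that the quadrilaterals are close to $1$. If $\rho$ is a character, this contradicts Proposition 6.1. Otherwise, the stabilizer in $S$ of the line spanned by the vector is a proper closed subgroup. The quadrilaterals project into its identity component, which contradicts Proposition 6.2. $\square$

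*Proof of Theorem 2.* By mollification, it suffices to prove the estimate with $C^r$ norms, for one large $r$. We may assume that $f_1,f_2$ are real and that $\int f_1\,d\mu=0$.

Consider first a flow. Let $\mathsf t'$ be the time component of $\tau$, and let $\bar{\mathsf t}=\int\mathsf t\,d\nu$. Let $\chi$ be smooth, equal to $0$ near $-\infty$ and to $1$ near $+\infty$. For $g=(k,s)$, put
$$F_i(z,g)=\big(\chi(s)-\chi(s-\mathsf t'(z))\big)f_i(p'(z)g).$$
The first factor sums to $1$ along each orbit of $\hat\sigma(z,g)=(\sigma z,\tau(z)^{-1}g)$. Hence the correlation equals
$$\frac1{\bar{\mathsf t}}\sum_{n}\iint F_1(z,g)\,F_2\big(\sigma^nz,\tau_n(z)^{-1}g\cdot(1,t)\big)\,dg\,d\nu.$$
For large $t$, we may restrict to $n_1\le n<n_2$, where $n_1=\lfloor ct\rfloor$ and $n_2=\lceil Ct\rceil$. We choose the constants so that $n_1\bar{\mathsf t}\le t/2$ and $n_2\bar{\mathsf t}\ge2t$.

Let $m=\lfloor\gamma t\rfloor$, with $\gamma$ small. Replace each $F_i$ by its conditional expectation given $z_{[-m,m]}$. The error is $O(t\theta^m)$. Next compose both functions with $\hat\sigma^m$. This does not change the integrals, and makes the functions depend only on the future.

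The transforms $\hat F_i(\rho)=\int F_i(\cdot,g)\rho(g)\,dg$ now have Lipschitz norms $O(e^{Cm}(1+|\rho|)^{C-r})$. Let $\mathsf b$ be the frequency of $\rho$ on the factor $\mathbb R$. By Plancherel's theorem, the $n$-th term is
$$\int e^{i\mathsf bt}\int\big\langle\mathcal L_\rho^n\hat F_1(\rho),\hat F_2(\rho)\big\rangle\,d\nu\,d\rho,$$
where $d\rho$ is the Plancherel measure. By Theorem 1, the representations with $|\rho|\ge b_0$ contribute $O(e^{Cm-cn})$.

For small $b_0$, the remaining representations are characters of $\mathbb R$ with $|\mathsf b|<b_0$. By analytic perturbation theory, the inner integral is then
$$\Theta(\mathsf b)^nQ(\mathsf b)+O(e^{Cm-cn}).$$
Here $\Theta$ and $Q$ are holomorphic in a fixed neighborhood of $[-b_0,b_0]$. We have $\Theta(\mathsf b)=1-i\bar{\mathsf t}\mathsf b+O(\mathsf b^2)$, $|Q|\le Ce^{Cm}$ and $Q(0)=0$. Moreover, $|\Theta|<1$ at the nonzero points of this interval. Summing over $n$ leaves
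$$\int_{-b_0}^{b_0}e^{i\mathsf bt}\,\frac{\Theta^{n_1}-\Theta^{n_2}}{1-\Theta}\,Q\,d\mathsf b.$$

Neither of the two terms has a pole. Keeping the endpoints fixed, move the contour for the first term to $\operatorname{Im}\mathsf b=\epsilon$, and for the second to $\operatorname{Im}\mathsf b=-\epsilon$. On the horizontal sides, use
$$|\Theta(\mathsf b)|\le\Theta(i\operatorname{Im}\mathsf b)=e^{\pm\epsilon\bar{\mathsf t}+O(\epsilon^2)}.$$
On the vertical sides, $|\Theta|$ stays below a constant less than $1$. For small $\epsilon$, both integrals are $O(e^{Cm-ct})$. Choosing $\gamma$ small finishes the proof for flows.

For a diffeomorphism there is no cutoff and no sum over $n$. The same approximation and the Peter–Weyl theorem reduce the estimate to Theorem 1 and the spectral gap of $\mathcal L$. $\square$

*Proof of Theorem 3.* The frame flow is an $SO(n-1)$-extension of the geodesic flow on the unit tangent bundle $M$ of $X$. The volume is the lift of a Hölder equilibrium state. By [BrG], the frame flow is ergodic when $n\ne7$ is odd, so A follows from B.

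Ergodicity implies transitivity. It remains to exclude a flat quotient, and we use the local maps $T$ of (2.1).

*Case I. $\varpi=\ell$ vanishes on the Lie algebra of $K$.* Then the strong foliations of the geodesic flow are jointly integrable. This is impossible for a contact Anosov flow.

*Case II. $\varpi=\ell$ does not vanish on the Lie algebra of $K$.* Then $n=3$. The real functions $T$ differ by local constants, so they define a class in $H^1(P;\mathbb R)$. This class has nonzero period on a $K$-orbit. But that circle lies in a fiber $SO(3)$ of $P\to X$, so its homology class is torsion. This is a contradiction.

*Case III. $\varpi=\pi_i$.* The maps $T$ extend $K$-equivariantly. They trivialize $P\times_KS_i$ locally, with locally constant transition functions. So this bundle is trivial over each fiber $S^{n-1}$ of $M\to X$. Over such a fiber, $P$ is the oriented frame bundle of the sphere.

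If $n\ne5$, then $K\to S_i$ is a covering and $n-2\ge2$. It is therefore an isomorphism on $\pi_{n-2}$, and $S^{n-1}$ is parallelizable. This forces $n=4$ or $8$ [BM]. If $n=5$, one of the bundles $\Lambda^2_\pm TS^4$ is trivial. But their first Pontryagin numbers are $\pm4$.

Thus there is no flat quotient, and Theorem 2 applies. $\square$

## Appendix: Proof of Proposition 8.2

Write $\mathsf N(\mathcal X,\delta)$ for the covering number of $\mathcal X$ at scale $\delta$. We use the following case of the product theorem for perfect Lie groups [HdS].

> There is a neighborhood $\mathcal U$ of $1$ in $S$ such that, for every $c>0$, there is $\epsilon_0>0$ with the following property for small $\delta$. Suppose $\mathcal X\subset\mathcal U$ satisfies:
>
> (a) $\mathsf N(\mathcal X,\delta)\le\delta^{-\dim S+c}$;
>
> (b) $\mathsf N(\pi_i\mathcal X,\varrho)\ge\delta^{\epsilon_0}\varrho^{-c}$ for all $i$ and all $\varrho\ge\delta$;
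>
> (c) $\mathcal X$ is not contained in the $\delta^{\epsilon_0}$-neighborhood of a proper closed connected subgroup.
>
> Then $\mathsf N(\mathcal X^3,\delta)\ge\delta^{-\epsilon_0}\mathsf N(\mathcal X,\delta)$.

The hypothesis of Proposition 8.2 passes to convolution powers, and $\|\mathsf m*P_\delta\|_2\le C\delta^{-\dim S/2}$. So it suffices to find $\epsilon>0$ such that
$$\|\mathsf m*\mathsf m*P_\delta\|_2\le\delta^\epsilon\|\mathsf m*P_\delta\|_2\quad\text{whenever}\quad\|\mathsf m*P_\delta\|_2\ge\delta^{-\gamma}.$$
A bounded number of squarings then proves the proposition.

Suppose this inequality fails. Apply Tao's noncommutative Balog–Szemerédi–Gowers theorem [Ta] to dyadic level sets of the smoothed measure, as in the proof of the flattening lemma in [BdS]. That step does not use simplicity. It gives a symmetric set $\mathcal Y$ and $g\in S$ such that:

- $\mathcal Y^2$ is covered by $\delta^{-O(\epsilon)}$ translates of $\mathcal Y$;
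- $\mathsf N(\mathcal Y,\delta)\le\delta^{-\dim S-O(\epsilon)}\|\mathsf m*P_\delta\|_2^{-2}$;
- the $O(\delta)$-neighborhood of $g\mathcal Y$ has $\mathsf m$-measure at least $\delta^{O(\epsilon)}$.

Put $\mathcal X=\mathcal Y^2\cap\mathcal U$. Cover $S$ by finitely many small balls. This shows that boundedly many translates of $\mathcal X$ cover $\mathcal Y$. Hence
$$\mathsf N(\mathcal X^3,\delta)\le\delta^{-O(\epsilon)}\mathsf N(\mathcal X,\delta),$$
and the $O(\delta)$-neighborhood of some translate of $\mathcal X$ has measure at least $\delta^{O(\epsilon)}$.

For small $\epsilon$, the bound on $\mathsf N(\mathcal Y,\delta)$ gives (a), with exponent $\min\{c,\gamma\}$. Nonconcentration near cosets of $\ker\pi_i$ gives (b). Nonconcentration near cosets of all proper closed connected subgroups gives (c). For $\epsilon$ much smaller than $\epsilon_0$, this contradicts the product theorem. $\square$
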